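\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[all]{xy}
\usepackage[textwidth=15cm, hcentering]{geometry}
\usepackage[colorlinks]{hyperref}
\swapnumbers

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theo*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{cons}[theo]{Construction}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\h}{\widehat}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}^\infty}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Loc}{\on{Loc}}
\newcommand{\Fun}{\on{Fun}}
\newcommand{\Map}{\on{Map}}
\newcommand{\map}{\on{map}}
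\newcommand{\Sec}{\on{Sec}}
\newcommand{\Gal}{\on{Gal}(\bar{\Q}/\Q)}

\title[Galois action on the stable cohomology of moduli of curves]{The Galois action on the stable cohomology of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the absolute Galois group of $\Q$ acts through the cyclotomic character on the stable cohomology of the moduli stacks of curves with finite constant coefficients. In fact, every stable class with coefficients in $\Z/p^m$ is defined over $\Q(\mu_{p^\infty})$. The proof extends the Madsen--Tillmann map to surface bundles made of profinite groups.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $\M_{g,n}$ be the moduli stack of smooth curves of genus $g$ with $n$ ordered marked points. The purpose of this paper is to prove the following result.

\begin{theo*}[\ref{theo-main}]
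Let $p$ be any prime and assume that $3i\leq 2g-5$. Every class in $H^i(\M_{g,n,\bar{\Q}},\Z/p^m)$ is the restriction of a class on $\M_{g,n,\Q(\mu_{p^\infty})}$. In particular, $\Gal$ acts on this group through the $p$-adic cyclotomic character.
\end{theo*}

Let us first explain the problem that this theorem solves.

\subsection*{Stable cohomology}

The \'etale cohomology of $\M_{g,\bar{\Q}}$ with finite coefficients is the cohomology of the mapping class group $\Gamma_g$. Harer showed in \cite{harer} that, in a fixed degree, it does not depend on $g$ once $g$ is large. Let $\MT$ be the Thom spectrum of the negative of the tautological line bundle on $\CP$. Using the Pontryagin--Thom construction, Madsen and Tillmann defined in \cite{madsentillmann} a map $B\Gamma_g\to\Omega_0^\infty\MT$. Madsen and Weiss proved in \cite{madsenweiss} that it is an isomorphism on integral homology in the stable range.

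Rationally, the stable cohomology is a polynomial ring on the classes $\kappa_j$. The mod $p$ cohomology, computed by Galatius in \cite{galatius}, is much larger. For instance, it has many classes of odd degree.

\subsection*{The Galois action}

The classes $\kappa_j$ are algebraic, so the stable cohomology with coefficients in $\Q_p$ is a sum of Tate twists. This gives no information about the torsion, and the analogous problem for abelian varieties shows that integral Galois modules can be subtle even when the rational ones are Tate. Indeed, Feng, Galatius and Venkatesh proved in \cite{fgv} that the Galois action on the symplectic $K$-theory of $\Z$, which is built from the stable moduli space of abelian varieties, involves unramified extensions of cyclotomic fields. At irregular primes, this action is not abelian.

This leaves the problem of determining the Galois action on the stable torsion for curves. Our theorem says that no field other than a cyclotomic field appears, whatever the prime and the degree. We also identify the action: it is given by the Adams operations of $\MT$.

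\subsection*{Content of the paper}

We work with profinite groups rather than with algebraic curves. Let $\Pi_2$ be the profinite completion of the fundamental group of the space of pairs of distinct points on a closed surface. A profinite surface bundle over a profinite group $G$ is an extension of $G$ by $\Pi_2$ which respects the two projections and the inertia group of the diagonal. The action on this inertia group defines a character $\chi_p:G\to\Z_p^\times$. Our main construction (theorem \ref{theo-classes}) attaches to any class of $H^*(\Omega^\infty_0\MT,\Z/p^m)$ a characteristic class in the continuous cohomology of $\ker\chi_p$.

The main theorem is the case where $G$ is the fundamental group of $\M_{g,\Q}$. It gives a K\"unneth formula for the stable cohomology of $\M_{g,n}$ over fields containing $\Q(\mu_{p^\infty})$ (corollary \ref{coro-kunneth}). Since the construction uses no algebraic geometry, it also applies to automorphisms of profinite mapping class groups that are not known to be of Galois origin (theorem \ref{theo-automorphisms}). Groups of such automorphisms are studied in Grothendieck--Teichm\"uller theory, see \cite{hls,nakamuraschneps,bonattorobertson}.

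\subsection*{Remaining questions}

The composition factors of the stable mod $p$ cohomology are Tate twists of $\FF_p$ by our theorem, but we do not know whether this representation is semisimple. We also do not know whether $\h{\Gamma}_g$ has continuous cohomology in the stable range beyond the classes constructed here. For this reason, theorem \ref{theo-automorphisms} is only a statement about these classes.

\subsection*{Related work}

The closest earlier result is that of \cite{fgv}. The idea of letting the Galois group act on completed sphere bundles goes back to the work of Quillen and Sullivan on the Adams conjecture (see \cite{sullivan}). Self-maps of the $p$-completion of $\CP$ indexed by $p$-adic units are already used in \cite{madsentillmann} to split the stable mapping class group. Our form of Poincar\'e duality is that of Atiyah \cite{atiyah}, in the fibrewise version of Becker and Gottlieb \cite{beckergottlieb}. For families of algebraic varieties there is a motivic form of this duality (see \cite{ayoub}). It should give another approach to the Galois case, but it does not apply to abstract automorphisms. Finally, the conditions defining a profinite surface bundle are modelled on Mochizuki's FC-admissible automorphisms \cite{mochizukicusp}.

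\section*{Notations}

\begin{itemize}
\item We fix a prime $p$ and a ring $\Lambda=\Z/p^m$. Cohomology of profinite groups is continuous, and cohomology of stacks is \'etale.

\item We fix a closed oriented surface $S$ of genus $g\geq 2$. We write $\Gamma_{g,n}$ (resp. $\Gamma_g^n$) for the pure mapping class group with $n$ marked points (resp. $n$ boundary components).

\item We use the language of $\infty$-categories. Mapping spaces are denoted $\Map$ and mapping spectra are denoted $\map$.

\item We write $\F$ for the stable $\infty$-category of spectra $A$ such that $\bigoplus_j\pi_jA$ is a finite $p$-group.

\item A profinite space is a pro-object in the $\infty$-category of $\pi$-finite spaces (see \cite[Appendix E]{lurie}). For a profinite group $G$, we put $BG=\{B(G/U)\}_U$, where $U$ runs through the open normal subgroups. We put $K=\{K(\Z/p^k,2)\}_k$.
\end{itemize}

\section*{Sketch of the proof}

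Let $P\to Y$ be a surface bundle with vertical tangent bundle $T$. The Madsen--Tillmann map is adjoint to a composite
\[\Sigma^\infty_+Y\to P^{-T}\to\MT.\]
The first map is defined by embedding the fibres in a Euclidean space, which has no meaning for profinite groups. However, it is determined by Poincar\'e duality, and Poincar\'e duality is determined by the decomposition of $S\times S$ into the diagonal and its complement. All the spaces in this decomposition are aspherical, and the fibres of their projections to $S$ have good fundamental groups in the sense of Serre. We use this to show that the decomposition survives profinite completion, provided we test it against local systems with values in $\F$.

In this way we obtain a Gysin map for any profinite surface bundle. When $\chi_p$ is trivial, there is also a map to $K$ that plays the role of the classifying map of $T$. Together they give maps
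\[[\MT,A]\to[BG,\Omega_0^\infty A]\]
which are natural in $A\in\F$. Every class of $H^*(\Omega_0^\infty\MT,\Lambda)$ is pulled back from some $\Omega^\infty_0A$, so this produces a characteristic class for each of them. We apply the construction to the fundamental group of $\M_{g,\Q(\mu_{p^\infty})}$ and conclude with the Madsen--Weiss theorem.

\section{Finite local systems}

In this section, every profinite space is of the form $BG$ or is equal to $K$, except for the fibres of maps between such spaces.

\begin{defi}
For a profinite space $X=\{X_i\}$, we put $\Loc(X)=\on{colim}_i\Fun(X_i,\F)$. If $A\in\Loc(X)$ is represented by functors $A_i$, its spectrum of sections is
\[\Sec(X,A)=\on{colim}_i\on{lim}_{X_i}A_i.\]
For an ordinary space $Y$, we put $\Loc(Y)=\Fun(Y,\F)$ and $\Sec(Y,A)=\on{lim}_YA$.
\end{defi}

The $\infty$-category $\Loc(X)$ is stable and has a bounded $t$-structure. Its heart is the category of finite $p$-primary continuous $\pi_1X$-modules. For $M$ in the heart, we have $\pi_{-j}\Sec(X,M)=H^j(X,M)$. A map $u$ from a space or a profinite space to $X$ induces a $t$-exact functor $u^*$. As $X$ is connected, the stalk at any point is a conservative functor.

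Brown--Comenetz duality \cite{browncomenetz} is an equivalence $D:\F^{\mathrm{op}}\to\F$. It induces an anti-equivalence of each $\Loc(X)$ which commutes with the functors $u^*$.

\subsection*{Direct images}

We say that a map of profinite spaces $f:E\to B$ with fibre $F$ is \emph{cohomologically finite} if $\bigoplus_jH^j(F,M)$ is finite for every $M$ in the heart of $\Loc(E)$. By induction on the Postnikov tower, $\Sec(F,A)$ then belongs to $\F$ for every $A\in\Loc(E)$.

\begin{prop}\label{prop-direct}
If $f$ is cohomologically finite, then $f^*$ has a right adjoint $f_*$ and a left adjoint $f_\sharp$. The stalk of $f_*A$ is $\Sec(F,A)$, and we have $\Sec(B,f_*A)\simeq\Sec(E,A)$.
\end{prop}

\begin{proof}
Represent $f$ by a cofiltered system of maps $f_i:E_i\to B_i$ of $\pi$-finite spaces, and $A$ by functors $A_i$. Let $R_i$ be the right Kan extension of $A_i$ along $f_i$, computed in spectra. Its homotopy groups are finite $p$-groups, and they vanish above a degree that does not depend on $i$. Consider the ind-object
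\[R=\{\tau_{\geq -k}R_i\}_{i,k}\]
of $\Loc(B)$. Any $C\in\Loc(B)$ is bounded below, so that
\[\Map(C,R)\simeq\on{colim}_i\Map(C_i,R_i)\simeq\Map(f^*C,A).\]

We have to show that $R$ lies in $\Loc(B)$. The ind-completion of the heart is the category of discrete $p$-primary torsion $\pi_1B$-modules, and $\pi_jR$ is the module $\pi_j\Sec(F,A)$. By assumption, this module is finite, and it is zero for almost all $j$. Each $\tau_{\geq-k}R$ is a finite extension of shifts of the $\pi_jR$, hence belongs to $\Loc(B)$. Moreover, the maps $\tau_{\geq -k}R\to\tau_{\geq -k-1}R$ are equivalences for large $k$, and their colimit is $R$. Thus we can take $f_*A=R$.

The formulas for the stalk and for the sections hold for each $R_i$. In a given degree, they are not affected by truncating $R_i$ far enough below, so they pass to the colimit. Finally, $Df_*D$ is left adjoint to $f^*$.
\end{proof}

\subsection*{Base change}

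If $f'$ is a fibration of ordinary spaces whose fibres are finite complexes, then $f'_*$ and $f'_\sharp$ also exist. They are given by the limit and the colimit over the fibres.

\begin{prop}\label{prop-base change}
Consider a commutative square
\[\xymatrix{E'\ar[r]^v\ar[d]_{f'}&E\ar[d]^f\\B'\ar[r]_u&B}\]
in which $f$ is cohomologically finite. Assume that $f'$ is either cohomologically finite, or a fibration over a connected ordinary space whose fibre is a finite complex. Assume also that the map of fibres $F'\to F$ is an isomorphism on cohomology with coefficients in any object of the heart of $\Loc(E)$. Then the canonical maps
\[u^*f_*\to f'_*v^*\qquad\text{and}\qquad f'_\sharp v^*\to u^*f_\sharp\]
are equivalences.
\end{prop}

\begin{proof}
On stalks, the first map is $\Sec(F,A)\to\Sec(F',A)$. This is an equivalence by induction on the Postnikov tower of $A$. The second map is obtained from the first by conjugating with $D$.
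\end{proof}

\section{Profinite surface bundles}

\subsection*{Two points on a surface}

Recall that a group $\Delta$ is good if $H^*(\h{\Delta},M)\to H^*(\Delta,M)$ is an isomorphism for every finite module $M$. Finitely generated free groups and surface groups are good. Moreover, profinite completion preserves the exactness of a short exact sequence whose kernel is finitely generated and whose quotient is good (see \cite[I, \S 2.6]{serre}).

Let $C$ be the real oriented blow-up of $S\times S$ along the diagonal. This is a compact manifold whose interior is the space of pairs of distinct points and whose boundary is the unit tangent bundle $US$. The two projections $C\to S$ agree on $US$. They are fibre bundles whose fibre is $S$ with an open disk removed. We choose a base point in $US$ and write
\[\Pi_\partial\to\Pi_2\rightrightarrows\Pi_1\]
for the profinite completions of the fundamental groups of $US$, $C$ and $S$.

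By the facts just recalled, the kernels $N_1$ and $N_2$ of the two maps $\Pi_2\to\Pi_1$ are the completed fundamental groups of the fibres. Likewise, the kernel $I$ of $\Pi_\partial\to\Pi_1$ is a central copy of $\h{\Z}$. The map $I\to N_1$ is injective, since by Marshall Hall's theorem a cyclic subgroup of a free group is a free factor of a subgroup of finite index. We can therefore see $\Pi_\partial$ as a subgroup of $\Pi_2$. It satisfies $\Pi_\partial\cap N_1=\Pi_\partial\cap N_2=I$.

\begin{lemm}\label{lemm-normalizer}
The normalizer of $I$ in $\Pi_2$ is $\Pi_\partial$.
\end{lemm}

\begin{proof}
The group $\Pi_\partial$ centralizes $I$ and surjects onto $\Pi_2/N_1$. Hence it suffices to show that $I$ is its own normalizer in $N_1$. This holds for the inertia group of any cusp in the profinite fundamental group of a hyperbolic surface, see \cite[Proposition 1.2]{mochizukicomb}.
\end{proof}

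\subsection*{The definition}

\begin{defi}
A \emph{profinite surface bundle} over a profinite group $G$ is an extension of profinite groups
\[1\to\Pi_2\to G_2\to G\to 1\]
such that $N_1$ and $N_2$ are normal in $G_2$, and such that every $G_2$-conjugate of $I$ is a $\Pi_2$-conjugate of $I$.
\end{defi}

Such bundles can be pulled back along continuous homomorphisms.

\begin{cons}\label{cons-diagram}
Given a profinite surface bundle, let $G_\partial$ be the normalizer of $I$ in $G_2$ and let $G_1=G_\partial/I$. The condition on $I$ says that $G_\partial\to G$ is onto. Its kernel is $\Pi_\partial$ by lemma \ref{lemm-normalizer}. It follows that the two maps $G_1\to G_2/N_j$ are isomorphisms. Inverting them, we get a diagram
\[\xymatrix{G_\partial\ar[r]&G_2\ar@<.5ex>[r]^{q_1}\ar@<-.5ex>[r]_{q_2}&G_1\ar[r]^{\pi}&G}\]
in which $\pi q_1=\pi q_2$, and in which both $q_j$ restrict to the quotient map $r:G_\partial\to G_1$. The maps $r$, $q_j$ and $\pi$ are onto, with kernels $I$, $N_j$ and $\Pi_1$.

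The conjugation action of $G_\partial$ on $I$ is trivial on $\Pi_\partial$, so it defines a character $G\to\h{\Z}^\times$. We denote its $p$-adic component by $\chi_p$.
\end{cons}

\begin{exam}\label{exam-mcg}
The group $\Pi_2$ has trivial center, since this is true of $N_1$ and $\Pi_1$. By \cite{anderson}, this implies that the Birman sequence $1\to\pi_1C\to\Gamma_{g,2}\to\Gamma_g\to 1$ remains exact after completion. The groups $N_j$ are the kernels of the two forgetful maps to $\h{\Gamma}_{g,1}$. The group $\Gamma_g^1$ centralizes $I$ and surjects onto $\Gamma_g$. Hence $\h{\Gamma}_{g,2}\to\h{\Gamma}_g$ is a profinite surface bundle, and its character is trivial.
\end{exam}

\begin{exam}\label{exam-arithmetic}
The group $\pi_1(\M_{g,n,\Q})$ is an extension of $\Gal$ by $\h{\Gamma}_{g,n}$ (see \cite{oda}). Hence the surjection $\pi_1(\M_{g,2,\Q})\to\pi_1(\M_{g,\Q})$ has kernel $\Pi_2$. The groups $N_j$ are the kernels of the two maps to $\pi_1(\M_{g,1,\Q})$, so they are normal. The first projection $\M_{g,2}\to\M_{g,1}$ is a family of once punctured curves, and $I\subset N_1$ is an inertia group at the puncture. By the branch cycle lemma, the monodromy preserves the $N_1$-conjugacy class of $I$ and acts on $I$ by the cyclotomic character. We thus have a profinite surface bundle for which $\chi_p$ is the $p$-adic cyclotomic character.
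\end{exam}

\subsection*{Models}

Let $P\to Y$ be a smooth oriented bundle with fibre $S$ over a connected space. Working fibrewise, we obtain a diagram of pointed spaces
\[UP\to C(P)\rightrightarrows P\to Y.\]

\begin{defi}
A \emph{model} of a profinite surface bundle is such a bundle $P\to Y$ together with a homomorphism $\pi_1C(P)\to G_2$ whose restriction to $\pi_1C$ is the completion map $\pi_1C\to\Pi_2$.
\end{defi}

We do not require the image to be dense. In particular, $S\to\ast$ is always a model. The universal bundle over $B\Gamma_g$ is a model of the two examples above.

Given a model, the group $\pi_1UP$ centralizes $I$ and thus maps to $G_\partial$. Passing to quotients, we get a map from the above diagram of spaces to
\[BG_\partial\to BG_2\rightrightarrows BG_1\to BG.\]
On the fibres of $r$, $q_1$ and $\pi$, this map is the profinite completion of a circle, of a surface with one boundary component, and of $S$. These are finite aspherical complexes with good fundamental groups. We have proved the following.

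\begin{lemm}\label{lemm-good}
The maps of profinite spaces induced by $r$, $q_1$ and $\pi$ are cohomologically finite. For any model, proposition \ref{prop-base change} applies to their comparison with $UP\to P$, $C(P)\to P$ and $P\to Y$. The same holds for the first projection of $G_1\times_GG_1$ and of $P\times_YP$.
\end{lemm}

\section{Poincar\'e duality}

We fix a profinite surface bundle over $G$.

\subsection*{The collapse map}

Let $s,t:W\to BG_1$ be two maps, with $s$ cohomologically finite. For $A\in\Loc(BG_1)$, the object $s_\sharp t^*A$ corepresents the functor $\Map(t^*A,s^*(-))$. Hence $s_\sharp t^*$ is functorial in the object $W$ of the category of profinite spaces over $BG_1\times BG_1$. We apply this to the commutative square of groups over $G_1\times G_1$ on the left, and obtain the square of functors on the right:
\begin{equation}\label{e-square}
\vcenter{\xymatrix{G_\partial\ar[r]^r\ar[d]&G_1\ar[d]^{\mathrm{diag}}\\G_2\ar[r]_-{(q_1,q_2)}&G_1\times_GG_1}}
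\qquad\qquad
\vcenter{\xymatrix{r_\sharp r^*\ar[r]\ar[d]&\id\ar[d]\\q_{1\sharp}q_2^*\ar[r]&\pi^*\pi_\sharp}}
\end{equation}
Here we have used proposition \ref{prop-base change} to identify $\mathrm{pr}_{1\sharp}\mathrm{pr}_2^*$ with $\pi^*\pi_\sharp$. We define an endofunctor of $\Loc(BG_1)$ by
\[\Theta=\on{cofib}(r_\sharp r^*\to\id).\]

The same constructions make sense for a smooth bundle $P\to Y$. In that case $\Theta A\simeq S^T\wedge A$, where $S^T$ is the fibrewise one-point compactification of the vertical tangent bundle. By lemma \ref{lemm-good}, restriction to a model commutes with all the direct images involved. It is then automatically compatible with their units and counits. Consequently, it carries the square (\ref{e-square}), and every map that we derive from it below, to its counterpart for $P\to Y$.

\begin{lemm}\label{lemm-pushout}
The square of functors (\ref{e-square}) is a pushout.
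\end{lemm}

\begin{proof}
This can be checked on a stalk, hence on the model $S\to\ast$. At a point $x$ of $S$, we obtain the colimits of a local system over four spaces: the circle $U_xS$, the point $x$, the blow-up of $S$ at $x$, and $S$ itself. These four spaces form a homotopy pushout square.
\end{proof}

The two horizontal maps of the square therefore have the same cofibre. This gives a map $\pi^*\pi_\sharp\to\Theta$, and by adjunction a map
\[\nu:\pi_\sharp\to\pi_*\Theta.\]

\begin{prop}\label{prop-duality}
The map $\nu$ is an equivalence.
\end{prop}

\begin{proof}
Again, we may pass to the model $S\to\ast$. For a local system $A$ on $S$, we obtain the map
\[\on{colim}_SA\to\Sec(S,S^T\wedge A)\]
whose value at $x$ is the projection to the homology of the pair $(S,S-\{x\})$. This is the Poincar\'e duality equivalence. Indeed, by induction on the Postnikov tower, one can take $A$ in the heart, and the map is then inverse to the cap product with the fundamental class.
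\end{proof}

\subsection*{The Gysin map}

We use the same letter for an object $A$ of $\F$ and for the constant local systems that it defines.

\begin{defi}
For $A\in\F$, the \emph{Gysin map} $\pi_!$ is the composite
\[\Sec(BG_1,\Theta A)\simeq\Sec(BG,\pi_*\Theta\pi^*A)\xrightarrow{\nu^{-1}}\Sec(BG,\pi_\sharp\pi^*A)\to\Sec(BG,A),\]
where the last map is induced by the counit.
\end{defi}

For a smooth bundle $P\to Y$, we have $\Sec(P,S^T\wedge A)\simeq\map(P^{-T},A)$, where $P^{-T}$ is the Thom spectrum of $-T$.

\begin{prop}\label{prop-PT}
For any model $P\to Y$, the square
\[\xymatrix{\Sec(BG_1,\Theta A)\ar[r]^{\pi_!}\ar[d]&\Sec(BG,A)\ar[d]\\\map(P^{-T},A)\ar[r]&\map(\Sigma_+^\infty Y,A)}\]
commutes, where the bottom map is induced by the Pontryagin--Thom map $\Sigma^\infty_+Y\to P^{-T}$.
\end{prop}

\begin{proof}
The square commutes if we put at the bottom the Gysin map of $P\to Y$, defined by the same formula. It remains to identify this map with the one induced by the Pontryagin--Thom map. This is classical (see \cite{atiyah,beckergottlieb}), and we recall the argument.

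We must show that, on each fibre $S$, the composite of $\nu$ with the Pontryagin--Thom map is the projection $S_+\wedge A\to A$. Embed $S$ in a Euclidean space $V$, with normal bundle $N$, and let $V^+$ be the one-point compactification of $V$. The composite in question is induced by
\[S_+\wedge V^+\to S_+\wedge\on{Th}(N)\to\on{Th}(T\oplus N)=S_+\wedge V^+\to V^+,\]
where the second map is the collapse onto a neighbourhood of the diagonal. Up to a canonical homotopy, it sends $(x,v)$ to the point $v-x$ of a small ball whose complement has been collapsed. Enlarging the ball and replacing $x$ by $sx$ for $s\in[0,1]$ gives a homotopy to $(x,v)\mapsto v$. The space of choices of an embedding and of small radii becomes contractible as the dimension of $V$ grows, so this homotopy exists in families.
\end{proof}

\section{The profinite Madsen--Tillmann map}

\subsection*{Orientations}

Let $e:\ast\to K$ be the base point. Its fibre is $B\Z_p$, so it is cohomologically finite. We put $\Theta_K=\on{cofib}(e_\sharp e^*\to\id)$.

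\begin{lemm}\label{lemm-universal}
There is an equivalence $\Sec(K,\Theta_KA)\simeq\map(\MT,A)$ which is natural in $A\in\F$.
\end{lemm}

\begin{proof}
Let $L$ be the tautological line bundle on $\CP$. Its circle bundle $S^\infty\to\CP$ maps to $e$. The resulting maps $\CP\to K$ and $S^1\to B\Z_p$ are isomorphisms on cohomology with coefficients in finite abelian $p$-groups. By proposition \ref{prop-base change}, $\Theta_KA$ pulls back to $S^L\wedge A$. By induction on its Postnikov tower, we get
\[\Sec(K,\Theta_KA)\simeq\Sec(\CP,S^L\wedge A)\simeq\map(\MT,A).\qedhere\]
\end{proof}

An \emph{orientation} of a profinite surface bundle is a continuous surjective homomorphism $t:I\to\Z_p$ which is invariant under conjugation by $G_\partial$. Orientations exist exactly when $\chi_p$ is trivial. In that case, the orientation of $S$ gives a preferred one, namely the projection $\h{\Z}\to\Z_p$.

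\begin{lemm}\label{lemm-orientation}
An orientation $t$ determines, up to a contractible choice, a commutative square
\[\xymatrix{BG_\partial\ar[r]\ar[d]_r&\ast\ar[d]^e\\BG_1\ar[r]_{c_t}&K}\]
which induces $Bt$ on fibres. This square gives an equivalence $\Theta A\simeq c_t^*\Theta_KA$ for $A\in\F$. If $t$ is the preferred orientation, the restriction of the square to a model is the one given by the classifying map $P\to\CP$ of $T$.
\end{lemm}

\begin{proof}
The Hochschild--Serre spectral sequence of $r$ gives
\[H^j(BG_1,BG_\partial;\Z/p^k)\cong H^{j-2}(G_1,\on{Hom}(I,\Z/p^k)).\]
Hence the space of squares with $K(\Z/p^k,2)$ in place of $K$ is equivalent to the set of invariant homomorphisms $I\to\Z/p^k$. The first claim follows by passing to the limit over $k$. The second follows from proposition \ref{prop-base change}. The same computation for the pair $(P,UP)$ shows that a square defined on a model is also determined by its effect on fibres, which proves the last claim.
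\end{proof}

\subsection*{Characteristic classes}

\begin{cons}\label{cons-alpha}
Let $t$ be an orientation and let $A\in\F$. The two lemmas give a composite
\[\map(\MT,A)\simeq\Sec(K,\Theta_KA)\xrightarrow{c_t^*}\Sec(BG_1,\Theta A)\xrightarrow{\pi_!}\Sec(BG,A).\]
Thus a map $a:\MT\to A$ determines a map $BG\to\Omega^\infty A$. Subtracting its value at the base point, we obtain a homotopy class of maps of profinite spaces
\[\alpha_t(a):BG\to\Omega_0^\infty A.\]
It is natural in $A$ and compatible with pullback of bundles. It depends only on $t$ and on the diagram of groups of construction \ref{cons-diagram}.
\end{cons}

The spectrum $\MT$ is bounded below and of finite type. Hence the spectra $A_k=\tau_{\leq k}(\MT/p^k)$ form a tower in $\F$, with compatible maps $a_k:\MT\to A_k$.

\begin{lemm}\label{lemm-tower}
The maps $a_k$ induce isomorphisms
\[\on{colim}_k[A_k,A]\cong[\MT,A]\quad\text{for }A\in\F,\qquad\on{colim}_kH^*(\Omega_0^\infty A_k,\Lambda)\cong H^*(\Omega_0^\infty\MT,\Lambda).\]
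\end{lemm}

\begin{proof}
The fibres of the maps $\MT\to\MT/p^k$ form the tower given by multiplication by $p$ on $\MT$. This multiplication is nilpotent on each homotopy group of $\map(\MT,A)$. Since $A$ is truncated, the first isomorphism follows.

For the second, we can assume that $\Lambda=\FF_p$. As the groups $\pi_j\MT$ are finitely generated, the tower $\{\pi_jA_k\}_k$ is pro-isomorphic to $\{\pi_j\MT/p^k\}_k$. We argue by induction on the Postnikov towers, using the colimit of the Serre spectral sequences. This reduces us to the isomorphism
\[\on{colim}_kH^*(K(M/p^k,j),\FF_p)\cong H^*(K(M,j),\FF_p)\]
for a cyclic group $M$ and $j\geq 1$. It is clear when $M$ is finite. When $M=\Z$, the fibres of $K(\Z,j)\to K(\Z/p^k,j)$ form the tower given by multiplication by $p$ on $K(\Z,j)$. This map is zero on reduced mod $p$ cohomology, and we conclude with the Serre spectral sequence.
\end{proof}

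Recall that the Madsen--Tillmann map $Y\to\Omega_0^\infty\MT$ of a smooth bundle is the adjoint of $\Sigma^\infty_+Y\to P^{-T}\to\MT$, translated to the component of zero.

\begin{theo}\label{theo-classes}
A profinite surface bundle over $G$ with an orientation $t$ determines a homomorphism of graded rings
\[\alpha_t^*:H^*(\Omega_0^\infty\MT,\Lambda)\to H^*(G,\Lambda)\]
which is compatible with pullback of bundles. If $t$ is the preferred orientation and $P\to Y$ is a model, then the composite of $\alpha_t^*$ with $H^*(G,\Lambda)\to H^*(Y,\Lambda)$ is induced by the Madsen--Tillmann map of $P$.
\end{theo}

\begin{proof}
The maps $\alpha_t(a_k)$ are compatible up to homotopy as $k$ varies. They therefore induce a ring homomorphism from $\on{colim}_kH^*(\Omega^\infty_0A_k,\Lambda)$ to $H^*(G,\Lambda)$, and lemma \ref{lemm-tower} identifies the source. By lemma \ref{lemm-orientation} and proposition \ref{prop-PT}, the restriction of $\alpha_t(a_k)$ to $Y$ is the Madsen--Tillmann map followed by $\Omega_0^\infty a_k$.
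\end{proof}

We simply write $\alpha^*$ when $t$ is the preferred orientation.

\subsection*{Adams operations}

A unit $\lambda\in\Z_p^\times$ defines a pointed automorphism of $K$. By lemma \ref{lemm-universal}, pulling back along it gives a natural automorphism of the functor $A\mapsto[\MT,A]$. By lemma \ref{lemm-tower}, this functor is pro-represented by the tower $\{A_k\}$ in the homotopy category of $\F$. We thus obtain an automorphism of this pro-object, and in turn a ring automorphism $\psi^\lambda$ of $H^*(\Omega_0^\infty\MT,\Lambda)$. We call it the \emph{Adams operation} of $\lambda$. Since $c_{\lambda t}\simeq\lambda\circ c_t$, we have
\begin{equation}\label{e-adams}
\alpha_{\lambda t}^*=\alpha_t^*\circ\psi^\lambda.
\end{equation}

\begin{prop}\label{prop-conjugation}
Consider any profinite surface bundle over $G$, and restrict it to $G^0=\ker\chi_p$. For $\gamma\in G$, let $\gamma^*$ be the automorphism of $H^*(G^0,\Lambda)$ induced by $x\mapsto\gamma x\gamma^{-1}$. Then
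\[\gamma^*\circ\alpha^*=\alpha^*\circ\psi^{\chi_p(\gamma)}.\]
\end{prop}

\begin{proof}
Lift $\gamma$ to $G_\partial$. Conjugation by this lift is an automorphism of the diagram of groups over $G^0$. It pulls back an orientation $t$ to $\chi_p(\gamma)t$. By construction \ref{cons-alpha}, we get $\gamma^*\alpha_t^*=\alpha^*_{\chi_p(\gamma)t}$, and we conclude with equation (\ref{e-adams}).
\end{proof}

\section{Proof of the main theorem}

\subsection*{The stable range}

We use the Madsen--Weiss theorem \cite{madsenweiss} together with Harer stability, in the range established by Boldsen \cite{boldsen} and Randal-Williams \cite{randalwilliams}.

\begin{theo}\label{theo-MW}
For all $n\geq 0$, the composite $B\Gamma_g^n\to B\Gamma_g\to\Omega_0^\infty\MT$ is an isomorphism on integral homology in the degrees $j$ such that $3j\leq 2g-2$.
\end{theo}

Let $R_n=H^*(\Omega_0^\infty\MT,\Lambda)[x_1,\ldots,x_n]$, where each $x_j$ has degree $2$. There is a ring homomorphism $R_n\to H^*(\Gamma_{g,n},\Lambda)$ which is given by the Madsen--Tillmann map on coefficients, and which sends $x_j$ to the Euler class of the tangent line at the $j$-th point. The following consequence is due to B\"odigheimer and Tillmann \cite{bodigheimertillmann}.

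\begin{coro}\label{coro-marked}
The map $R_n\to H^*(\Gamma_{g,n},\Lambda)$ is an isomorphism in the degrees $i$ such that $3i\leq 2g-5$.
\end{coro}

\begin{proof}
It is induced by a map $B\Gamma_{g,n}\to\Omega_0^\infty\MT\times(\CP)^n$ of spaces over $(\CP)^n$. On homotopy fibres, we find the map of theorem \ref{theo-MW}. By the relative Serre spectral sequence, the relative homology vanishes in the degrees $j$ with $3j\leq 2g-2$. This includes the degree $i+1$.
\end{proof}

\subsection*{The Galois action}

We fix an embedding $\bar{\Q}\subset\mathbb{C}$, which identifies $H^*(\M_{g,n,\bar{\Q}},\Lambda)$ with $H^*(\Gamma_{g,n},\Lambda)$. Let $k_0=\Q(\mu_{p^\infty})$.

\begin{theo}\label{theo-main}
There is a homomorphism of graded rings $R_n\to H^*(\M_{g,n,k_0},\Lambda)$ whose composite with the restriction to $H^*(\M_{g,n,\bar{\Q}},\Lambda)$ is an isomorphism in the degrees $i$ such that $3i\leq 2g-5$. In these degrees, the action of $\Gal$ on $H^i(\M_{g,n,\bar{\Q}},\Lambda)$ factors through the $p$-adic cyclotomic character.
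\end{theo}

\begin{proof}
Consider the profinite surface bundle of example \ref{exam-arithmetic}. The kernel of $\chi_p$ is $\pi_1(\M_{g,k_0})$. Theorem \ref{theo-classes} gives a ring homomorphism
\[H^*(\Omega^\infty_0\MT,\Lambda)\xrightarrow{\alpha^*}H^*(\pi_1(\M_{g,k_0}),\Lambda)\to H^*(\M_{g,k_0},\Lambda)\to H^*(\M_{g,n,k_0},\Lambda).\]
We extend it to $R_n$ by sending $x_j$ to the first Chern class of the tangent line at the $j$-th point. Here we use the element $\exp(2\pi\sqrt{-1}/p^m)$ of $k_0$ to identify $\mu_{p^m}$ with $\Lambda$.

The universal bundle over $B\Gamma_g$ is a model. Hence, by the second part of theorem \ref{theo-classes}, the composite $R_n\to H^*(\Gamma_{g,n},\Lambda)$ is the map of corollary \ref{coro-marked}. This proves the first assertion. The second follows, since a class that comes from $\M_{g,n,k_0}$ is fixed by $\on{Gal}(\bar{\Q}/k_0)$.
\end{proof}

The proof also determines the action. By proposition \ref{prop-conjugation}, it is given by the Adams operations on the image of $H^*(\Omega_0^\infty\MT,\Lambda)$, and each $x_j$ spans a copy of $\Lambda(-1)$.

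\begin{coro}
Assume that $g\geq 6$. The field cut out by the Galois modules $H^i(\M_{g,n,\bar{\Q}},\Z/p^m)$, for $3i\leq 2g-5$ and $m\geq 1$, is exactly $\Q(\mu_{p^\infty})$. Their composition factors are all of the form $\FF_p(j)$.
\end{coro}

\begin{proof}
This field is contained in $k_0$ by the theorem. The reverse inclusion holds because $\kappa_1$ spans a copy of $\Z_p(-1)$ in $H^2(\M_{g,n,\bar{\Q}},\Z_p)$. Finally, a simple finite $p$-primary $\Z_p^\times$-module is killed by $p$, and the pro-$p$ group $1+p\Z_p$ acts trivially on it. It is therefore a character of $\FF_p^\times$.
\end{proof}

\subsection*{Cohomology over other fields}

Theorem \ref{theo-main} says more than the triviality of a Galois action: it also forces the vanishing of differentials in the Hochschild--Serre spectral sequence.

\begin{coro}\label{coro-kunneth}
Let $k$ be a field containing $\Q(\mu_{p^\infty})$ and take $\Lambda=\FF_p$. Then the product map
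\[H^*(\on{Spec}k,\FF_p)\otimes R_n\to H^*(\M_{g,n,k},\FF_p)\]
is an isomorphism in the degrees $i$ such that $3i\leq 2g-5$.
\end{coro}

\begin{proof}
Consider the spectral sequence with $E_2^{a,b}=H^a(\on{Spec}k,H^b(\M_{g,n,\bar{k}},\FF_p))$. For $3b\leq 2g-5$, theorem \ref{theo-main} shows that $E_2^{a,b}=H^a(\on{Spec}k,\FF_p)\otimes R_n^b$ and that all these classes are permanent cycles. Hence no nonzero differential starts or ends in the stated range of total degrees. In that range, the product map is an isomorphism on associated graded groups.
\end{proof}

\subsection*{Automorphisms of profinite mapping class groups}

Let $\mathfrak{A}_g$ be the group of continuous automorphisms of $\h{\Gamma}_{g,2}$ that preserve $N_1$, $N_2$ and the conjugacy class of $I$. Note that $I$ is topologically generated by the Dehn twist about a curve bounding a disk that contains the two marked points. Since $\Pi_2=N_1N_2$, the group $\mathfrak{A}_g$ acts on $\h{\Gamma}_g$. Each $\phi\in\mathfrak{A}_g$ sends this Dehn twist to a conjugate of one of its powers, with exponent in $\h{\Z}^\times$. We write $\chi_p(\phi)$ for the $p$-adic component of this exponent.

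\begin{theo}\label{theo-automorphisms}
Let $\alpha^*:H^*(\Omega^\infty_0\MT,\Lambda)\to H^*(\h{\Gamma}_g,\Lambda)$ be the map given by example \ref{exam-mcg}. For all $\phi\in\mathfrak{A}_g$, we have
\[\phi^*\circ\alpha^*=\alpha^*\circ\psi^{\chi_p(\phi)}.\]
Thus $\mathfrak{A}_g$ preserves the image of $\alpha^*$ and acts on it through $\chi_p$. In the degrees $i$ such that $3i\leq 2g-5$, this image maps isomorphically to $H^i(\Gamma_g,\Lambda)$.
\end{theo}

\begin{proof}
Inner automorphisms act trivially on cohomology and have trivial character. We can thus assume that $\phi(I)=I$. Then $\phi$ is an automorphism of the diagram of construction \ref{cons-diagram}, and it pulls back an orientation $t$ to $\chi_p(\phi)t$. The formula follows from construction \ref{cons-alpha} and equation (\ref{e-adams}). The last assertion follows from theorem \ref{theo-classes} and corollary \ref{coro-marked}.
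\end{proof}

\end{document}
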